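\documentclass[12pt,tbtags,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\HK}{\mathcal{K}}
\newcommand{\HL}{\mathcal{L}}
\newcommand{\HM}{\mathcal{M}}
\newcommand{\HN}{\mathcal{N}}
\newcommand{\HB}{\mathcal{B}}
\newcommand{\HC}{\mathcal{C}}
\newcommand{\HD}{\mathcal{D}}
\newcommand{\HF}{\mathcal{F}}
\newcommand{\HG}{\mathcal{G}}
\newcommand{\HP}{\mathcal{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
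\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Jordan extensions]{Jordan extensions, Helton's conjecture, and higher order local Dirichlet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hilbert space operator $T$ is $n$-symmetric if $e^{-itT^*}e^{itT}$ is a polynomial in $t$ of degree less than $n$. We prove Helton's conjecture that every $(2m-1)$-symmetric operator has an extension $A+N$, where $A$ is self-adjoint, $AN=NA$, and $N^m=0$. The case $m=2$ is a theorem of Helton and Agler. The extension can be chosen with the same norm and spectrum as $T$. Alternatively, $N$ can be taken to be a direct sum of copies of one explicit $m\times m$ matrix, and this determines the extremal operators of the class. The same method characterizes, for every $m$, the $(2m-1)$-isometries that extend to a commuting sum of a unitary and a nilpotent operator with a prescribed norm bound. It also characterizes the $2m$-isometries that extend, apart from a unitary summand, to a direct integral of shifts on local Dirichlet spaces of order $m$.
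\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\HH$ be a separable complex Hilbert space and let $n\in\N$. An operator $T\in\HB(\HH)$ is called $n$-symmetric if
$$\alpha_n(T)=\sum_{k=0}^n(-1)^k\binom nk T^{*k}T^{n-k}=0 .$$
Since $e^{-itT^*}e^{itT}=\sum_{j\ge0}\frac{(it)^j}{j!}\alpha_j(T)$, this says that $\|e^{itT}x\|^2$ is a polynomial in $t\in\R$ of degree $<n$ for every $x\in\HH$. The $1$-symmetric operators are the self-adjoint ones. A nonnegative polynomial has even degree, so every $2m$-symmetric operator is $(2m-1)$-symmetric, and only odd $n$ need to be considered.

We say that $T$ is a \emph{part} of $R$, or that $R$ is an \emph{extension} of $T$, if $VT=RV$ for some isometry $V$. A \emph{Jordan operator of order $m$} is a bounded operator $J=A+N$ with $A=A^*$, $AN=NA$, and $N^m=0$. Every part of such an operator is $(2m-1)$-symmetric. The basic example is multiplication by $x$ on the Sobolev space of order $m-1$ on an interval.

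These operators were introduced by Helton \cite{He70,He72a,He72b}, and we refer to the converse assertion, which goes back to these papers, as Helton's conjecture. Helton proved it for $3$-symmetric operators that have a cyclic vector and satisfy further technical conditions. His proof uses the conjugate point theory of Sturm--Liouville operators. Ball and Helton \cite{BH80} developed the connection with disconjugacy and spectral factorization in higher order, again under additional hypotheses. Agler \cite{Ag80} proved the case $m=2$ in full, and a later proof of that case is due to McCullough and Russo \cite{MR16}. For matrices the conjecture holds for all $m$, see \cite{AHS98}. As far as we know, the general statement has remained open for every $m\ge3$. Our main result is the following.

\begin{theorem}\label{Helton}
Let $m\in\N$ and $T\in\HB(\HH)$. Then $T$ is $(2m-1)$-symmetric if and only if it is a part of a Jordan operator $J$ of order $m$.

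Furthermore, one can choose $J$ so that $\|J\|=\|T\|$ and $\sigma(J)=\sigma(T)$.
\end{theorem}

If one keeps track of $\im T=(T-T^*)/2i$ instead of the norm, then a single nilpotent matrix suffices. For $c>0$ define the $m\times m$ matrix
\begin{equation}\label{Nmc}
N_{m,c}=2ic\left[\begin{matrix}0&1&\cdots&1\\ &0&\ddots&\vdots\\ &&\ddots&1\\ &&&0\end{matrix}\right],
\end{equation}
and let $\HF_{m,c}$ be the class of all $(2m-1)$-symmetric operators $T$ with $\im T\ge-cI$. Of course, each $(2m-1)$-symmetric operator is in $\HF_{m,c}$ for large $c$. Following Agler \cite{Ag88}, we call $T\in\HF_{m,c}$ \emph{extremal} if the range of $V$ reduces $R$ whenever $R\in\HF_{m,c}$ and $V$ is an isometry with $VT=RV$.

\begin{theorem}\label{Model}
Let $m\in\N$, $c>0$, and $T\in\HB(\HH)$.

(a) $T\in\HF_{m,c}$ if and only if $T$ is a part of $A\otimes I+I\otimes N_{m,c}$ for some bounded self-adjoint operator $A$. One can choose $A$ with $\sigma(A)=\sigma(T)$.

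(b) Up to unitary equivalence, the operators $A\otimes I+I\otimes N_{m,c}$ are exactly the extremal elements of $\HF_{m,c}$.
\end{theorem}

There are parallel questions for the unit circle $\T$. Write
$$\beta_n(T)=\sum_{k=0}^n(-1)^{n-k}\binom nkT^{*k}T^k ,$$
so that $T$ is an $n$-isometry when $\beta_n(T)=0$. In this case
$$P_T(t)=\sum_{j=0}^{n-1}\binom tj\beta_j(T),\qquad t\in\R,$$
is the unique operator polynomial with $P_T(k)=T^{*k}T^k$ for $k=0,1,2,\dots$. McCullough and Russo \cite{MR16} characterized the $3$-isometries that have an extension $U+N$, where $U$ is unitary, $UN=NU$, $N^2=0$, and $\|N\|$ is at most a given number. We obtain such a theorem in every order. Let $\HP_m$ be the space of polynomials of degree $<m$. For $\rho>1$ let $J_{m,\rho}$ be the translation $p(t)\mapsto p(t+1)$ on $\HP_m$, where $\|p\|^2=\sum_{k\ge0}\rho^{-2k}|p(k)|^2$.

\begin{theorem}\label{Odd}
Let $m\in\N$, $\rho>1$, and $T\in\HB(\HH)$. The following are equivalent:

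(a) $T$ is a part of an operator $U+N$, where $U$ is unitary, $UN=NU$, $N^m=0$, and $\|U+N\|\le\rho$,

(b) $T$ is a $(2m-1)$-isometry and $P_T(t+1)\le\rho^2P_T(t)$ for all $t\in\R$,

(c) $T$ is a part of $U\otimes J_{m,\rho}$ for some unitary operator $U$.
\end{theorem}

It will follow that a $(2m-1)$-isometry whose spectrum omits a point of $\T$ has an extension $U+N$ of the same norm, and that every invertible $(2m-1)$-isometry is similar to a part of such an operator.

For even order the prototype is the theorem of Agler and Stankus that every $2$-isometry extends to a Brownian unitary (\cite{AS}, Part II). A Brownian unitary is the direct sum of a unitary operator and a direct integral of shifts on local Dirichlet spaces. Luo, Gu, and Richter \cite{LGR} introduced local Dirichlet spaces of higher order. For $w\in\T$ the space $\HD^m_w$ consists of the functions $f=p+(z-w)^mg$ with $p\in\HP_m$ and $g\in H^2$, and the local Dirichlet integral of order $m$ is $D^m_w(f)=\|g\|^2_{H^2}$. For $\varepsilon>0$ let $B_{m,\varepsilon}$ be multiplication by $z$ on $\HD^m_1$ with the norm
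\begin{equation}\label{epsnorm}
\|f\|^2=\varepsilon\|f\|^2_{H^2}+D^m_1(f).
\end{equation}
This is one of the $2m$-isometries with rank one defect that occur in Theorem 1.1 of \cite{LGR}. If $U$ is unitary, then $U\otimes B_{m,\varepsilon}$ is a direct integral of operators $wB_{m,\varepsilon}$, $w\in\T$, and $wB_{m,\varepsilon}$ is unitarily equivalent to the corresponding shift on $\HD^m_w$.

\begin{theorem}\label{Even}
Let $m\in\N$ and $T\in\HB(\HH)$. The following are equivalent:

(a) for some $\varepsilon>0$ there are unitary operators $U_0,U$ such that $T$ is a part of $U_0\oplus(U\otimes B_{m,\varepsilon})$,

(b) $T$ is a $2m$-isometry and $P_T(t+1)\ge P_T(t)$ for all $t\in\R$.

If (b) holds, then (a) holds for every sufficiently small $\varepsilon>0$.
\end{theorem}

The inequality in (b) is automatic for $m=1$, and we recover the Agler--Stankus theorem. It also holds for the expansive $2m$-isometries with finite rank defect that were studied in \cite{LGR}. In higher order the inequalities in Theorems \ref{Odd} and \ref{Even} can fail, so these theorems do not provide a model for all $n$-isometries. Function space models for classes of $n$-isometries can be found in \cite{Ry19,GGR22,LR23}, and extensions of a different type for expansive $3$-isometries in \cite{CS24}. The papers \cite{BMS21,Su26} concern $n$-isometric liftings, where the given operator is a compression to a co-invariant subspace.

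Our plan of proof is taken from \cite{LGR}. There $\Delta=T^*T-I$ is positive and has finite rank, and the decisive step is to give the finite dimensional space $[\ran\Delta]_{T^*}$ a new norm
\begin{equation}\label{LGRnorm}
\sum_jc_j\la\Delta T^jx,T^jx\ra ,\qquad c_j>0,
\end{equation}
see Lemma 8.4 and Theorem 8.5 of \cite{LGR}. The defect by itself gives only a seminorm. The sum of its translates is a norm, and in that norm the structure theorem for matrices of \cite{AHS98} applies. We will also analyze a defect operator first and then sum its translates. Two things have to be added. The theorem on matrices is replaced by a factorization of positive operator polynomials that is compatible with translations. Furthermore, for Theorems \ref{Helton}--\ref{Odd} we match the defect and the weights so that the sum (\ref{LGRnorm}) telescopes to the original norm, as it does in the de Branges--Rovnyak model of a contraction. Factorization of positive polynomials was applied to these problems before in \cite{BH80,MR16}, and our use of translation invariance is related to the symmetrization arguments of \cite{Ag80,MR16}.

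Section 2 collects the classical results that we need and the easy implications. The factorization is Theorem \ref{Factor}. In Section 4 we prove Theorems \ref{Model} and \ref{Helton}, in this order. There we also treat groups with unbounded generators (Theorem \ref{Groups}) and characterize Sobolev inner products (Corollary \ref{Sobolev}). Theorem \ref{Odd} is proved in Section 5 and Theorem \ref{Even} in Section 6. We close with three examples.

\section{Preliminaries}

An operator polynomial is a polynomial in a real variable whose coefficients are bounded operators. We identify $\HK\otimes\HP_m$ with the space of $\HK$-valued polynomials of degree $<m$. Recall that $T$ is an $n$-isometry if and only if $\|T^kx\|^2$ is a polynomial in $k\ge0$ of degree $<n$ for every $x$. In this case
\begin{equation}\label{shiftP}
T^*P_T(t)T=P_T(t+1),\qquad t\in\R,
\end{equation}
because both sides are polynomials that agree at $t=0,1,2,\dots$. For the same reason $P_T(t)=V^*P_R(t)V$ whenever $R$ is an $n$-isometry and $V$ is an isometry with $VT=RV$.

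We will use three classical theorems.

\medskip
\noindent\emph{The operator Fej\'er--Riesz theorem} (\cite{Ro68}, also see \cite{DR10}). If $R(\zeta)=\sum_{|k|\le d}R_k\zeta^k$ has coefficients in $\HB(\HH)$ and $R(\zeta)\ge0$ on $\T$, then there is $\Theta(\zeta)=\sum_{k=0}^d\Theta_k\zeta^k$ with $\Theta_k\in\HB(\HH)$ and $R(\zeta)=\Theta(\zeta)^*\Theta(\zeta)$ on $\T$.

\medskip
\noindent\emph{The Sylvester--Rosenblum theorem} (\cite{Ro56}). If $A$ and $B$ are bounded operators, then the spectrum of the map $Y\mapsto AY-YB$ is contained in $\sigma(A)-\sigma(B)$. In particular, if the two spectra are disjoint, then $AY=YB$ implies $Y=0$.

\medskip
\noindent\emph{The Markov--Kakutani theorem} (\cite{Co90}, Section V.10). A commuting family of continuous affine self-maps of a nonempty compact convex subset of a locally convex space has a common fixed point.

\begin{lemma}\label{FRline}
Let $F$ be a $\HB(\HH)$-valued polynomial of degree $\le2d$ with $F(t)\ge0$ for all $t\in\R$. Then $F(t)=Q(t)^*Q(t)$ for an operator polynomial $Q$ of degree $\le d$.
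\end{lemma}

\begin{proof}
Set $\zeta=(t-i)/(t+i)$. The polynomials $(t-i)^j(t+i)^{2d-j}$, $0\le j\le2d$, form a basis of $\HP_{2d+1}$, and dividing them by $(1+t^2)^d$ gives $\zeta^{j-d}$. Hence $(1+t^2)^{-d}F(t)$ is a nonnegative trigonometric polynomial in $\zeta$ of degree $\le d$. Factor it as $\Theta(\zeta)^*\Theta(\zeta)$ and take $Q(t)=(t+i)^d\Theta(\zeta)$.
\end{proof}

The next lemma contains the well-known necessary conditions.

\begin{lemma}\label{Easy}
(a) If $T$ is a part of a Jordan operator $J=A+N$ of order $m$, then $T$ is $(2m-1)$-symmetric and $\sigma(T)\subseteq\sigma(J)=\sigma(A)$.

(b) If $T$ is a part of $R=U+N$, where $U$ is unitary, $UN=NU$, and $N^m=0$, then $T$ is a $(2m-1)$-isometry and
$$0\le P_T(t+1)\le\|R\|^2P_T(t),\qquad t\in\R .$$
\end{lemma}

\begin{proof}
(a) If $VT=JV$ with $V$ isometric, then $\|e^{itT}x\|^2=\|e^{itN}Vx\|^2$, which is a polynomial of degree $\le2m-2$. A commuting nilpotent summand does not change the spectrum, so $\sigma(J)=\sigma(A)\subseteq\R$. Thus the resolvent set of $J$ is connected, and the invariant subspace $\ran V$ is invariant for every resolvent of $J$. This gives $\sigma(T)\subseteq\sigma(J)$.

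(b) Write $R=U(I+M)$ with $M=U^*N$. Then $M$ commutes with $U$, $M^m=0$, and $\|I+M\|=\|R\|$. The polynomial $G(t)=\sum_{j<m}\binom tjM^j$ satisfies $G(0)=I$ and $G(t+1)=(I+M)G(t)$. Hence $R^k=U^kG(k)$ and $P_R(t)=G(t)^*G(t)$. The assertions follow for $R$, and then by compression for $T$.
\end{proof}

If the spectrum omits a point of the circle, then information at the integers extends to all real $t$.

\begin{lemma}\label{Log}
Let $A,X\in\HB(\HH)$, and suppose that $\sigma(A)$ is a proper subset of $\T$. Let $F$ be an operator polynomial with $F(k)=A^{*k}XA^k$ for $k=0,1,2,\dots$. Then there is $Z\in\HB(\HH)$ with $e^{iZ}=A$ and $F(t)=e^{-itZ^*}Xe^{itZ}$ for all $t\in\R$.
\end{lemma}

\begin{proof}
Use a branch of the logarithm to define $Z=-i\log A$, with spectrum in a real interval of length $\ell<2\pi$. By the Sylvester--Rosenblum theorem the map $\HG(Y)=i(YZ-Z^*Y)$ on $\HB(\HH)$ has spectrum in $i[-\ell,\ell]$. It satisfies $e^{t\HG}(Y)=e^{-itZ^*}Ye^{itZ}$, so $e^{k\HG}(X)=F(k)$ for $k\ge0$. Hence $(e^{\HG}-1)^n(X)=0$ for $n>\deg F$. The entire function $(e^z-1)/z$ has no zeros on $\sigma(\HG)$, and therefore $\HG^n(X)=0$. Thus $e^{t\HG}(X)$ is a polynomial in $t$, and it must equal $F(t)$.
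\end{proof}

\section{A translation invariant factorization}

The following theorem takes over the role that finite dimensionality plays in \cite{LGR}.

\begin{theorem}\label{Factor}
Let $\Gamma=\R$ or $\Gamma=\{0,1,2,\dots\}$, and let $T_s\in\HB(\HH)$, $s\in\Gamma$, satisfy $T_0=I$ and $T_{s+r}=T_sT_r$. Let $F$ be a $\HB(\HH)$-valued polynomial of degree $\le2m-2$ such that
$$F(t)\ge0\quad\text{and}\quad T_s^*F(t)T_s=F(t+s)\qquad\text{for all }t\in\R,\ s\in\Gamma .$$
Then there are a Hilbert space $\HK$, a $\HB(\HH,\HK)$-valued polynomial $Q$ of degree $<m$, and isometries $U_s\in\HB(\HK)$ with $U_0=I$ and $U_{s+r}=U_sU_r$, such that $\HK=\bigvee_{t\in\R}\ran Q(t)$ and
\begin{equation}\label{covariance}
F(t)=Q(t)^*Q(t),\qquad Q(t)T_s=U_sQ(t+s)
\end{equation}
for all $t\in\R$ and $s\in\Gamma$.
\end{theorem}

\begin{proof}
To an operator matrix $G=[G_{jk}]_{j,k=0}^{m-1}\in\HB(\HH^m)$ we attach the polynomial
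$$K_G(u,v)=\sum_{j,k=0}^{m-1}u^jv^kG_{jk},\qquad u,v\in\R .$$
It determines $G$. Moreover, $G\ge0$ if and only if $K_G(u,v)=Q(u)^*Q(v)$ for some polynomial $Q(t)=\sum_{j<m}t^jQ_j$ whose coefficients map $\HH$ into a Hilbert space. Indeed, if $G\ge0$, then one can take the $Q_j$ to be the columns of $G^{1/2}$. Set
$$\HC=\{G\in\HB(\HH^m):G\ge0\text{ and }K_G(t,t)=F(t)\text{ for all }t\in\R\}.$$
This set is convex and closed in the weak operator topology, and it is nonempty by Lemma \ref{FRline}. If $G\in\HC$ and $Q$ is as above, then $\|Q(t)\|^2=\|F(t)\|$. By Lagrange interpolation the $Q_j$ are fixed linear combinations of $Q(0),\dots,Q(m-1)$. Thus $\HC$ is bounded, and hence compact in the weak operator topology.

For $s\in\Gamma$ define a linear map $\Phi_s$ on $\HB(\HH^m)$ by
$$K_{\Phi_sG}(u,v)=T_s^*K_G(u-s,v-s)T_s .$$
The entries of $\Phi_sG$ are fixed linear combinations of the operators $T_s^*G_{jk}T_s$, so $\Phi_s$ is continuous in the weak operator topology. We also have $\Phi_s\Phi_r=\Phi_{s+r}$. Let $G\in\HC$ correspond to $Q$. Then $\Phi_sG$ corresponds to the polynomial $Q(t-s)T_s$, so it is positive, and
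$$K_{\Phi_sG}(t,t)=T_s^*F(t-s)T_s=F(t).$$
Hence $\Phi_s\HC\subseteq\HC$. By the Markov--Kakutani theorem there is $G\in\HC$ with $\Phi_sG=G$ for all $s\in\Gamma$.

Write $K_G(u,v)=Q(u)^*Q(v)$ and let $\HK=\bigvee_t\ran Q(t)$. Then $F(t)=Q(t)^*Q(t)$, and the fixed point property says that
$$\la Q(v-s)T_sx,Q(u-s)T_sy\ra=\la Q(v)x,Q(u)y\ra$$
for all $u,v\in\R$ and $x,y\in\HH$. Therefore the rule
\begin{equation}\label{defU}
U_sQ(t)x=Q(t-s)T_sx
\end{equation}
extends to a well-defined linear isometry on $\HK$. The remaining assertions follow from (\ref{defU}).
\end{proof}

If $\Gamma=\R$, then $(U_s)$ is a unitary group, and (\ref{defU}) shows that it is strongly continuous whenever $(T_s)$ is. We record the two cases that will be used most.

\begin{corollary}\label{FactorR}
Suppose that in Theorem \ref{Factor} we have $\Gamma=\R$ and $T_s=e^{isT}$ for some $T\in\HB(\HH)$. Then $U_s=e^{isA}$ for a bounded self-adjoint operator $A$ with $\sigma(A)\subseteq\sigma(T)$, and
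\begin{equation}\label{infinitesimal}
Q(t)T=AQ(t)-iQ'(t),\qquad t\in\R .
\end{equation}
\end{corollary}

\begin{proof}
By Stone's theorem $U_s=e^{isA}$ for a possibly unbounded self-adjoint operator $A$. The right hand side of (\ref{defU}) is differentiable in $s$. Hence $Q(t)x$ is in the domain of $A$ and $iAQ(t)x=-Q'(t)x+iQ(t)Tx$. This is (\ref{infinitesimal}).

Let $E$ be the spectral measure of $A$, let $\Omega\subseteq\R\setminus\sigma(T)$ be a compact interval, and let $A_\Omega$ be the restriction of $A$ to $\ran E(\Omega)$. Suppose that the polynomial $E(\Omega)Q(t)$ is not zero, and let $Y\ne0$ be its leading coefficient. If we apply $E(\Omega)$ to (\ref{infinitesimal}) and compare the terms of highest degree, then we obtain $YT=A_\Omega Y$. Since $\sigma(A_\Omega)\subseteq\Omega$, this contradicts the Sylvester--Rosenblum theorem. Thus $E(\Omega)Q(t)=0$ for all $t$, and hence $E(\Omega)=0$. It follows that $E$ is supported on the compact set $\sigma(T)\cap\R$.
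\end{proof}

\begin{corollary}\label{FactorN}
Let $T\in\HB(\HH)$, and let $F$ be an operator polynomial of degree $\le2m-2$ with $F(t)\ge0$ and $T^*F(t)T=F(t+1)$ for all $t\in\R$. Then there are a unitary operator $U$ on a Hilbert space $\HK$ and a $\HB(\HH,\HK)$-valued polynomial $Q$ of degree $<m$ such that
$$F(t)=Q(t)^*Q(t),\qquad Q(t)T=UQ(t+1),\qquad t\in\R .$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{Factor} with $T_s=T^s$, and let $U$ be a unitary extension of the isometry $U_1$.
\end{proof}

\section{Jordan extensions of $n$-symmetric operators}

Equation (\ref{infinitesimal}) says that the map $x\mapsto Q(\cdot)x$ intertwines $T$ with $A-i\,d/dt$, which formally is a Jordan operator on $\HK\otimes\HP_m$. If we simply took $F(t)=e^{-itT^*}e^{itT}$, then this map would be isometric for the seminorm $\|p(0)\|$, in which differentiation is not bounded. This is the reason for factoring a defect and summing its translates.

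We begin with a continuous version of (\ref{LGRnorm}). Fix $c>0$ and give $\HP_m$ the norm
\begin{equation}\label{Laguerre}
\|p\|^2=2c\int_0^\infty|p(t)|^2e^{-2ct}\,dt .
\end{equation}
If $L_k$ is the $k$-th Laguerre polynomial, then the functions $e_k(t)=L_k(2ct)$, $0\le k<m$, form an orthonormal basis. Since $L_k'=-\sum_{j<k}L_j$, we have $-ie_k'=2ic\sum_{j<k}e_j$. Thus we may identify $\HP_m$ with $\C^m$ in such a way that
$$N_{m,c}\,p=-ip',\qquad(e^{isN_{m,c}}p)(t)=p(t+s).$$

\begin{theorem}\label{Groups}
Let $(T_s)_{s\in\R}$ be a strongly continuous group on $\HH$ such that $P(t)=T_t^*T_t$ is an operator polynomial of degree $\le2m-2$, and let $c>0$ satisfy $P'(0)\le2cI$. Then there are a strongly continuous unitary group $(U_s)$ on a Hilbert space $\HK$ and an isometry $V:\HH\to\HK\otimes\C^m$ with
$$VT_s=(U_s\otimes e^{isN_{m,c}})V,\qquad s\in\R .$$
If $T_s=e^{isT}$ with $T\in\HB(\HH)$, then $VT=(A\otimes I+I\otimes N_{m,c})V$ for a self-adjoint operator $A$ with $\sigma(A)=\sigma(T)$.
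\end{theorem}

\begin{proof}
Set $F(t)=P(t)-\frac1{2c}P'(t)$. The identity $P(t+s)=T_s^*P(t)T_s$ and its derivative with respect to $t$ give $F(t+s)=T_s^*F(t)T_s$. By hypothesis $F(0)\ge0$, hence $F(s)=T_s^*F(0)T_s\ge0$ for all $s\in\R$. Let $Q$ and $U_s$ be as in Theorem \ref{Factor}, and define $V:\HH\to\HK\otimes\HP_m$ by $Vx=Q(\cdot)x$. Then
\begin{align*}
\|Vx\|^2&=2c\int_0^\infty\la F(t)x,x\ra e^{-2ct}\,dt\\
&=-\int_0^\infty\frac d{dt}\left(e^{-2ct}\la P(t)x,x\ra\right)dt=\|x\|^2 .
\end{align*}
The intertwining relation is the second identity of (\ref{covariance}). The last assertion follows from Corollary \ref{FactorR}, together with Lemma \ref{Easy} (a) for the inclusion $\sigma(T)\subseteq\sigma(A)$.
\end{proof}

For part (b) of Theorem \ref{Model} we need to know the operators that intertwine two of the models. Let $Z$ be the $m\times m$ matrix with $Ze_0=0$ and $Ze_k=e_{k-1}$ for $k\ge1$.

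\begin{lemma}\label{Intertwiners}
For $j=1,2$ let $A_j\in\HB(\HK_j)$ be self-adjoint, and set $J_j=A_j\otimes I+I\otimes N_{m,c}$. If $Y$ is bounded and $YJ_1=J_2Y$, then $Y=\sum_{k=0}^{m-1}Y_k\otimes Z^k$, where $Y_kA_1=A_2Y_k$ for each $k$.
\end{lemma}

\begin{proof}
Write $N=N_{m,c}$. From $Ye^{isJ_1}=e^{isJ_2}Y$ we obtain
$$(e^{-isA_2}\otimes I)Y(e^{isA_1}\otimes I)=(I\otimes e^{isN})Y(I\otimes e^{-isN}).$$
The left hand side is bounded for $s\in\R$ and the right hand side is a polynomial in $s$. Hence both sides equal $Y$. Thus $Y(A_1\otimes I)=(A_2\otimes I)Y$ and $Y(I\otimes N)=(I\otimes N)Y$. Since $I+N/(2ic)=(I-Z)^{-1}$, we also have $Y(I\otimes Z)=(I\otimes Z)Y$. This means that $Y$ is an upper triangular block Toeplitz matrix, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Model}]
(a) All entries of the matrix $\im N_{m,c}+cI$ equal $c$, so this matrix is positive. Together with Lemma \ref{Easy} (a) this shows that each part of $A\otimes I+I\otimes N_{m,c}$ is in $\HF_{m,c}$. Conversely, if $T\in\HF_{m,c}$, then $P(t)=e^{-itT^*}e^{itT}$ satisfies $P'(0)=-2\im T\le2cI$, and Theorem \ref{Groups} applies.

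(b) Let $J_1$ be as in Lemma \ref{Intertwiners}, and suppose that $VJ_1=RV$, where $V$ is isometric and $R\in\HF_{m,c}$. By (a) there are an operator $J_2$ of the same form and an isometry $V'$ with $V'R=J_2V'$. The lemma applies to the isometry $Y=V'V$. For $y\in\HK_1$ we get
$$\|y\|^2=\|Y(y\otimes e_0)\|^2=\|Y_0y\|^2$$
and
$$\|y\|^2=\|Y(y\otimes e_{m-1})\|^2=\sum_{k=0}^{m-1}\|Y_ky\|^2 .$$
Hence $Y=Y_0\otimes I$. The range of $Y_0$ is closed and invariant for the self-adjoint operator $A_2$, so $\ran Y$ reduces $J_2$. Since $R^*=V'^*J_2^*V'$, it follows that $\ran V$ reduces $R$. Thus $J_1$ is extremal.

Conversely, let $T$ be extremal. By (a) it is unitarily equivalent to the restriction of some $J=A\otimes I+I\otimes N_{m,c}$ to a reducing subspace. The orthogonal projection onto this subspace commutes with $J$, so it has the form given in Lemma \ref{Intertwiners}. As it is self-adjoint, it equals $Y_0\otimes I$ for an orthogonal projection $Y_0$ that commutes with $A$. Therefore $T$ is unitarily equivalent to $(A|\ran Y_0)\otimes I+I\otimes N_{m,c}$.
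\end{proof}

To preserve the norm we use the defect $I-T^*T$ and take all weights in (\ref{LGRnorm}) equal to $1$.

\begin{proof}[Proof of Theorem \ref{Helton}]
The equivalence follows from Lemma \ref{Easy} (a) and Theorem \ref{Model} (a). In particular, $(2m-1)$-symmetric operators have real spectrum. For the last assertion we may assume that $\|T\|=1$. By Lemma \ref{Easy} (a) it suffices to find a Jordan extension $J$ of order $m$ with $\|J\|\le1$ and $\sigma(J)\subseteq\sigma(T)$.

Let $P(t)=e^{-itT^*}e^{itT}$. Then
$$F(t)=e^{-itT^*}(I-T^*T)e^{itT}=P(t)-T^*P(t)T$$
satisfies the hypotheses of Theorem \ref{Factor} with $T_s=e^{isT}$. Let $Q$ and $A$ be as in Corollary \ref{FactorR}. On the vector space $\HK\otimes\HP_m$ define
$$(A_1p)(t)=Ap(t),\qquad N_1p=-ip',\qquad J_1=A_1+N_1,$$
and let $\HL_0$ be the subspace on which
$$\|p\|_*^2=\sum_{k=0}^\infty\|(J_1^kp)(0)\|^2$$
is finite. Clearly $J_1$ maps $\HL_0$ contractively into itself. We have $(J_1^kA_1p)(0)=A(J_1^kp)(0)$, so $A_1$ maps $\HL_0$ into itself and is bounded and symmetric for $\|\cdot\|_*$. The same argument shows that $(A_1-\lambda)^{-1}$ acts boundedly on $\HL_0$ for $\lambda\notin\sigma(A)$. It follows that $N_1=J_1-A_1$ acts boundedly on $\HL_0$ as well. Let $\HL$ be the Hilbert space obtained from $\HL_0$ by factoring out the null vectors and completing. Then $J_1$ induces a Jordan operator of order $m$ on $\HL$, again denoted by $J_1$, with $\|J_1\|\le1$ and $\sigma(J_1)\subseteq\sigma(A)\subseteq\sigma(T)$.

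Set $V_1x=Q(\cdot)x$. By (\ref{infinitesimal}) we have $V_1T=J_1V_1$, hence
$$\|V_1x\|_*^2=\sum_{k=0}^\infty\la(I-T^*T)T^kx,T^kx\ra=\|x\|^2-\|V_0x\|^2 ,$$
where $V_0$ is the positive square root of the strong limit of $T^{*k}T^k$.

Since $\|V_0Tx\|=\|V_0x\|$, there is an isometry $J_0$ on $\overline{\ran V_0}$ with $V_0T=J_0V_0$. The function
$$\|e^{itJ_0}V_0x\|^2=\lim_{k\to\infty}\|e^{itT}T^kx\|^2$$
is a pointwise limit of polynomials of degree $\le2m-2$, so it is such a polynomial. Thus $J_0$ is $(2m-1)$-symmetric and has real spectrum. An isometry with real spectrum is a self-adjoint unitary operator. If $\lambda=\pm1$ is an eigenvalue of $J_0$ with eigenprojection $E$, then $EV_0\ne0$ and $EV_0(T-\lambda)=0$, so $\lambda\in\sigma(T)$.

We conclude that $J=J_0\oplus J_1$ has the required properties, and that the isometry $Vx=V_0x\oplus V_1x$ satisfies $VT=JV$.
\end{proof}

In the cyclic case we obtain a Sobolev space model with positive weights. No regularity assumption is needed.

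\begin{corollary}\label{Sobolev}
Let $\HH$ be the completion of $\C[x]$ in an inner product for which multiplication by $x$ extends to a bounded operator $T$. Then $T$ is $(2m-1)$-symmetric if and only if there is a compactly supported positive $m\times m$ matrix-valued measure $[\mu_{jk}]$ on $\R$ with
$$\la f,g\ra=\sum_{j,k=0}^{m-1}\int f^{(j)}\overline{g^{(k)}}\,d\mu_{jk},\qquad f,g\in\C[x].$$
\end{corollary}

\begin{proof}
Suppose that $T$ is $(2m-1)$-symmetric, and let $VT=(A+N)V$ be as in Theorem \ref{Helton}. Set $y_j=N^jV1/j!$. By Taylor's formula
$$Vf=f(A+N)V1=\sum_{j<m}f^{(j)}(A)y_j .$$
Thus we can take $\mu_{jk}=\la E(\cdot)y_j,y_k\ra$, where $E$ is the spectral measure of $A$.

Conversely, assume that the formula holds and let $f\in\C[x]$. The Taylor series of $e^{itx}f(x)$ and its derivatives converge uniformly on compact sets. Hence $\|e^{itT}f\|^2$ is obtained by inserting $e^{itx}f(x)$ into the formula. The exponential factors cancel, and what remains is a polynomial in $t$ of degree $\le2m-2$. So $\la\alpha_{2m-1}(T)f,f\ra=0$ on a dense subspace.
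\end{proof}

\section{Jordan extensions of $(2m-1)$-isometries}

Here the defect is $I-\rho^{-2}T^*T$, and the weights in (\ref{LGRnorm}) are $c_j=\rho^{-2j}$.

\begin{proof}[Proof of Theorem \ref{Odd}]
(a) $\Rightarrow$ (b) follows from Lemma \ref{Easy} (b).

(b) $\Rightarrow$ (c): By (\ref{shiftP}) the polynomial $F(t)=P_T(t)-\rho^{-2}P_T(t+1)$ satisfies the hypotheses of Corollary \ref{FactorN}. Let $Q$ and $U$ be as in that corollary, and define $V:\HH\to\HK\otimes\HP_m$ by $Vx=Q(\cdot)x$. Then $VT=(U\otimes J_{m,\rho})V$. Since $\|T^kx\|^2$ grows only polynomially, we have
\begin{align*}
\|Vx\|^2&=\sum_{k=0}^\infty\rho^{-2k}\la F(k)x,x\ra\\
&=\sum_{k=0}^\infty\left(\rho^{-2k}\|T^kx\|^2-\rho^{-2k-2}\|T^{k+1}x\|^2\right)=\|x\|^2 .
\end{align*}

(c) $\Rightarrow$ (a): We have $\|J_{m,\rho}\,p\|^2=\rho^2(\|p\|^2-|p(0)|^2)$ and $(J_{m,\rho}-I)^m=0$. Hence $U\otimes J_{m,\rho}=U\otimes I+U\otimes(J_{m,\rho}-I)$ has the form required in (a).
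\end{proof}

An invertible $2m$-isometry is a $(2m-1)$-isometry (\cite{AS}, Proposition 1.23). Thus part (b) of the next corollary covers all invertible $n$-isometries.

\begin{corollary}\label{Invertible}
Let $T\in\HB(\HH)$ be a $(2m-1)$-isometry.

(a) If $\sigma(T)$ does not contain $\T$, then $T$ is a part of an operator $U+N$, where $U$ is unitary, $UN=NU$, $N^m=0$, and $\|U+N\|=\|T\|$.

(b) If $T$ is invertible, then it is similar to a part of $U\otimes J_{m,\sqrt3}$ for some unitary operator $U$.
\end{corollary}

\begin{proof}
(a) If $\|T\|\le1$, then the polynomials $\|T^kx\|^2$ are bounded, so $T$ is an isometry and has a unitary extension. Assume that $\|T\|>1$. The spectrum of an $n$-isometry is either the closed unit disc or a subset of $\T$ (\cite{AS}, Lemma 1.21). Hence Lemma \ref{Log} gives $Z$ with $e^{iZ}=T$ and $P_T(t)=e^{-itZ^*}e^{itZ}$. Then
$$P_T(t+1)=e^{-itZ^*}T^*Te^{itZ}\le\|T\|^2P_T(t),$$
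and we apply Theorem \ref{Odd} with $\rho=\|T\|$.

(b) Choose $C$ such that $\max_{[0,2]}|r'|\le C\int_0^1|r|$ for all $r\in\HP_{2m-1}$, and fix a positive integer $n\ge5C$. Let $p\in\HP_{2m-1}$ and $r(u)=p(nu)$. For $0\le s\le2$ the mean value theorem gives
$$\sum_{k=0}^{n-1}|p(k+s)-p(k)|\le2C\int_0^1|r| ,\qquad\sum_{k=0}^{n-1}|p(k)|\ge(n-C)\int_0^1|r| .$$
Hence
\begin{equation}\label{average}
\sum_{k=0}^{n-1}|p(k+s)-p(k)|\le\frac12\sum_{k=0}^{n-1}|p(k)|,\qquad0\le s\le2 .
\end{equation}

Now give $\HH$ the equivalent norm $\|x\|_*^2=\sum_{k=0}^{n-1}\|T^kx\|^2$. Fix $x$, and set $p(t)=\la P_T(t)x,x\ra$ and $p_*(t)=\sum_{k=0}^{n-1}p(t+k)$. Then $p_*(j)=\|T^jx\|_*^2$ for $j\ge0$. Since $T$ is invertible, (\ref{shiftP}) shows that $p(j)=\|T^jx\|^2\ge0$ for all $j\in\Z$. Thus (\ref{average}), applied to $p(j+\cdot)$, implies that
$$\tfrac12p_*(j)\le p_*(j+s)\le\tfrac32p_*(j),\qquad j\in\Z,\ 0\le s\le2 .$$
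It follows that $p_*(t+1)\le3p_*(t)$ for all $t\in\R$. This is condition (b) of Theorem \ref{Odd} for $T$ acting on $(\HH,\|\cdot\|_*)$, with $\rho=\sqrt3$.
\end{proof}

\section{Expansive $2m$-isometries and local Dirichlet spaces}

In this section the defect is $\Delta=T^*T-I$, as in \cite{LGR}. We first describe $B=B_{m,\varepsilon}$. Each $f\in\HD^m_1$ has a unique representation
$$f(z)=\sum_{j=0}^{m-1}a_j(z-1)^j+(z-1)^mg(z),\qquad g\in H^2,$$
and (\ref{epsnorm}) is equivalent to $\sum_j|a_j|^2+\|g\|_{H^2}^2$. Multiplication by $z$ replaces $a_j$ by $a_j+a_{j-1}$, where $a_{-1}=0$, and it replaces $g$ by $a_{m-1}+zg$. This gives the identity $D^m_1(zf)=D^m_1(f)+|a_{m-1}|^2$ of \cite{LGR}, Lemma 9.3. Define $\pi:\HD^m_1\to\HP_m$ by
$$(\pi f)(t)=\sum_{j=0}^{m-1}\binom tja_{m-1-j}.$$
By Pascal's rule and polarization we obtain
\begin{align}
(\pi Bf)(t)&=(\pi f)(t+1),\label{piB}\\
\la Bf,Bh\ra&=\la f,h\ra+(\pi f)(0)\overline{(\pi h)(0)}.\label{defectB}
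\end{align}
Set $\HM=\ker\pi=(z-1)^mH^2$ and $\HN=\HD^m_1\ominus\HM$. Then $\pi$ maps $\HN$ bijectively onto $\HP_m$, and
$$B=\left[\begin{matrix}S&C\\0&A\end{matrix}\right]\quad\text{on }\HM\oplus\HN .$$
It follows from (\ref{defectB}) that $S$ is an isometry, that $S^*C=0$, and that
\begin{equation}\label{CA}
\|Cf\|^2+\|Af\|^2=\|f\|^2+|(\pi f)(0)|^2,\qquad f\in\HN .
\end{equation}

The factorization will provide a map into $\HK\otimes\HN$, and the next lemma will supply the remaining components. It is an abstract form of the way in which the norm is recovered from the defect in \cite{AM19} and in Lemma 10.1 of \cite{LGR}.

\begin{lemma}\label{Integrate}
Let $T,D\in\HB(\HH)$, let $\tilde S\in\HB(\HL)$ be an isometry, and let $Y\in\HB(\HH,\HL)$ satisfy $\tilde S^*Y=0$ and
$$\|DTx\|^2=\|Dx\|^2+\|Yx\|^2,\qquad x\in\HH .$$
Then there are a unitary operator $U_0$ on a Hilbert space $\HK_0$ and operators $W\in\HB(\HH,\HL)$, $W_0\in\HB(\HH,\HK_0)$ such that
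$$WT=\tilde SW+Y,\qquad W_0T=U_0W_0,\qquad W^*W+W_0^*W_0=D^*D .$$
\end{lemma}

\begin{proof}
The map $DTx\mapsto Dx\oplus Yx$ extends to an isometry from $\overline{\ran DT}$ into $\HH\oplus\ker\tilde S^*$. We let it be zero on the orthogonal complement and obtain a contraction $y\mapsto Ly\oplus Ey$ on $\HH$ with $LDT=D$ and $EDT=Y$. Define
$$Wx=\sum_{k=0}^\infty\tilde S^kEL^kDx .$$
The terms are mutually orthogonal, because $E$ takes values in $\ker\tilde S^*$. Since $\|Ey\|^2\le\|y\|^2-\|Ly\|^2$, the series converges and $\|Wx\|\le\|Dx\|$. Furthermore,
$$WTx=Yx+\sum_{k=1}^\infty\tilde S^kEL^{k-1}Dx=Yx+\tilde SWx,$$
and so $\|WTx\|^2=\|Yx\|^2+\|Wx\|^2$. Thus $W_0=(D^*D-W^*W)^{1/2}$ satisfies $\|W_0Tx\|=\|W_0x\|$ for all $x$. The map $W_0x\mapsto W_0Tx$ defines an isometry on $\overline{\ran W_0}$, and we take $U_0$ to be a unitary extension of it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Even}]
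(a) $\Rightarrow$ (b): Let $R=U\otimes B$ and $f\in\HK\otimes\HD^m_1$. By (\ref{piB}) and (\ref{defectB}) we have
$$\|R^{k+1}f\|^2-\|R^kf\|^2=\|((I\otimes\pi)f)(k)\|^2,\qquad k\ge0 .$$
The right hand side is a polynomial in $k$ of degree $\le2m-2$ that is nonnegative on $\R$. Hence $R$ satisfies (b). Condition (b) is preserved when we add a unitary summand and when we pass to a part.

(b) $\Rightarrow$ (a): Apply Corollary \ref{FactorN} to $F(t)=P_T(t+1)-P_T(t)$. We obtain $U$ and $Q$ with
\begin{equation}\label{Qdefect}
Q(t)T=UQ(t+1),\qquad\|Q(0)x\|^2=\|Tx\|^2-\|x\|^2 .
\end{equation}
For $x\in\HH$ let $f_x$ be the unique $\HK$-valued polynomial in $z$ of degree $<m$ with $(I\otimes\pi)f_x=Q(\cdot)x$. It does not depend on $\varepsilon$, and there is $M>0$ such that $\|f_x\|^2_{\HK\otimes H^2}\le M\|x\|^2$ for all $x$. Fix any $\varepsilon$ with $0<\varepsilon\le1/M$. The local Dirichlet integral of order $m$ vanishes on polynomials of degree $<m$, so the norm of $f_x$ in $\HK\otimes\HD^m_1$ is at most $\|x\|$.

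Let $Xx$ be the orthogonal projection of $f_x$ onto $\HK\otimes\HN$. Then $X$ is a contraction and $(I\otimes\pi)Xx=Q(\cdot)x$. By (\ref{piB}) and (\ref{Qdefect}),
$$(I\otimes\pi)XTx=UQ(\cdot+1)x=(I\otimes\pi)(U\otimes A)Xx .$$
Since $I\otimes\pi$ is one-to-one on $\HK\otimes\HN$, this means that $XT=(U\otimes A)X$.

Now set $D=(I-X^*X)^{1/2}$, $\tilde S=U\otimes S$, and $Y=(U\otimes C)X$. Then $\tilde S^*Y=0$, and (\ref{CA}) and (\ref{Qdefect}) give
\begin{align*}
\|DTx\|^2-\|Dx\|^2&=\|Q(0)x\|^2+\|Xx\|^2-\|(I\otimes A)Xx\|^2\\
&=\|(I\otimes C)Xx\|^2=\|Yx\|^2 .
\end{align*}
Let $U_0$, $W_0$, and $W$ be as in Lemma \ref{Integrate}. Then $Vx=W_0x\oplus Wx\oplus Xx$ defines an isometry, and
$$VT=\left[\begin{matrix}U_0&0&0\\0&U\otimes S&U\otimes C\\0&0&U\otimes A\end{matrix}\right]V=\bigl(U_0\oplus(U\otimes B)\bigr)V .$$
This proves (a) for every $\varepsilon\le1/M$.
\end{proof}

\begin{remark}
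The size of $\varepsilon$ was used only to ensure that $\|X\|\le1$. If $m=1$, then $|\pi f|^2=(\|B\|^2-1)\|f\|^2$ for $f\in\HN$, and hence $\|X\|\le1$ exactly when $\|T\|\le\|B\|$. So in this case the proof also gives the optimal norm bound of Agler and Stankus.
\end{remark}

Let $\HN_T=[\ran\Delta]_{T^*}$ denote the $T^*$-invariant subspace generated by the range of $\Delta$. If $T$ is an expansive $2m$-isometry and $\Delta$ has finite rank, then $\sigma(T^*|\HN_T)$ is a finite subset of $\T$, see Theorem 1.4 of \cite{LGR}. A much weaker condition suffices for an extension.

\begin{corollary}
Let $T$ be a $2m$-isometry with $\Delta\ge0$. If $\sigma(T^*|\HN_T)$ is a proper subset of $\T$, then $T$ satisfies the conditions of Theorem \ref{Even}.
\end{corollary}

\begin{proof}
Let $A_T=(T^*|\HN_T)^*$ and $\Delta_0=\Delta|\HN_T$. The space $\HN_T^\perp$ is $T$-invariant and contained in $\ker\Delta$. Hence
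$$P_T(k+1)-P_T(k)=T^{*k}\Delta T^k=A_T^{*k}\Delta_0A_T^k\oplus0,\qquad k\ge0 .$$
By Lemma \ref{Log} we have $P_T(t+1)-P_T(t)=e^{-itZ^*}\Delta_0e^{itZ}\oplus0\ge0$ for all $t\in\R$.
\end{proof}

\section{Examples}

Our first example shows how the construction of Theorem \ref{Groups} is related to the differential equations in Helton's work.

\begin{example}
Let $T$ be multiplication by $x$ on the Sobolev space on $[0,1]$ with
$$\|f\|^2=|f(0)|^2+\int_0^1|f'|^2\,dx .$$
Let $\kappa\in(0,\pi/2)$ solve $\kappa\tan\kappa=1$, and set $c=1/(2\kappa)$. The polynomial $F=P-\kappa P'$ from the proof of Theorem \ref{Groups} is given by
$$\la F(t)f,f\ra=|f(0)|^2+\int_0^1\left(|f'+i(t-\kappa)f|^2-\kappa^2|f|^2\right)dx .$$
The function $h(x)=\kappa\tan(\kappa(1-x))$ solves the Riccati equation $h'+h^2=-\kappa^2$ with $h(0)=1$ and $h(1)=0$. An integration by parts shows that $F(t)=Q(t)^*Q(t)$, where
$$Q(t)f=f'-hf+i(t-\kappa)f\in L^2[0,1].$$
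This polynomial satisfies (\ref{infinitesimal}) with $A$ equal to multiplication by $x$. In the basis $e_0=1$, $e_1=1-t/\kappa$ we get $Vf=(f'-hf)\otimes e_0-i\kappa f\otimes e_1$. Thus the fact that $V$ is isometric is the identity
$$|f(0)|^2+\int_0^1|f'|^2\,dx=\int_0^1\left(|f'-hf|^2+\kappa^2|f|^2\right)dx .$$
In general Theorem \ref{Factor} produces $Q$ without any differential equation having to be solved.
\end{example}

The remaining examples show that the inequalities in Theorems \ref{Odd} and \ref{Even} cannot be omitted.

\begin{example}
Let $p(t)=t^2-t+\frac18$, which is positive on $\Z$, and let $T$ be the bilateral shift on the space of sequences with norm $\|a\|^2=\sum_{k\in\Z}p(k)|a_k|^2$. Then $T$ is an invertible $3$-isometry. If $\delta_0$ is the sequence with a single $1$ at $k=0$, then $\la P_T(\frac12)\delta_0,\delta_0\ra=p(\frac12)<0$. By Lemma \ref{Easy} (b), $T$ is not a part of any commuting sum of a unitary and a nilpotent operator. Hence similarity cannot be replaced by unitary equivalence in Corollary \ref{Invertible} (b).
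\end{example}

\begin{example}
Let $p(t)=1+t^2+t^3$, and let $T$ be the unilateral shift on the space with norm $\|a\|^2=\sum_{k\ge0}p(k)|a_k|^2$. Then $T$ is an expansive $4$-isometry. But
$$\la(P_T(t+1)-P_T(t))\delta_0,\delta_0\ra=(3t+2)(t+1)$$
is negative for $-1<t<-\frac23$. Thus $T$ has no extension as in Theorem \ref{Even}, for any $m$.
\end{example}

\end{document}
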